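\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\FF{\mathbb F}\def\PP{\mathbb P}
\def\O{\mathcal O}\def\A{\mathcal A}\def\F{\mathcal F}\def\I{\mathcal I}
\def\Zl{\ZZ_{(\ell)}}
\def\ch{\operatorname{ch}}\def\Pic{\operatorname{Pic}}
\def\Ext{\operatorname{Ext}}\def\End{\operatorname{End}}

\title{Cycles of higher dimension on holomorphic\\ symplectic varieties of K3 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
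\maketitle
\vspace{-1.5cm}

\begin{abstract}
We prove the integral Hodge conjecture for cycles of dimension or codimension at most $252$ on a very general polarized variety of $K3^{[n]}$-type, away from an explicit set of primes dividing $30(n-1)$. In each dimension this set is empty for infinitely many locally complete families. As an application, the conjecture holds in all degrees on the Hilbert scheme of $n\le 230$ points of a very general polarized K3 surface.
\end{abstract}

For a smooth complex projective variety $X$, let $Z_k(X)$ be the group of Hodge classes in $H_{2k}(X,\ZZ)$ modulo the classes of algebraic cycles. The {\em integral Hodge conjecture} for $k$-cycles is the statement $Z_k(X)=0$. It can fail when $K_X$ is trivial, already for curves on abelian varieties \cite{EGS}. Mongardi and Ottem \cite{MO} proved that $Z_1(X)=0$ for projective irreducible holomorphic symplectic (IHS) varieties of $K3^{[n]}$-type and of generalized Kummer type, and Perry \cite{Pe1} proved an analogue for two-dimensional Calabi--Yau categories. In the intermediate degrees on varieties of $K3^{[n]}$-type, Markman \cite{Ma5} and Charles--Markman \cite{CM} constructed many cycles with rational coefficients. The integral results that we know of concern fourfolds, where the lattice $H^4$ can be written down \cite{SV,Nov}.

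Here we pass from curves to cycles of higher dimension. Let $X$ be of $K3^{[n]}$-type, $n\ge2$, with Beauville--Bogomolov form $q$. Let $h$ be a primitive ample class of divisibility $\gamma$, and put $D=(2n-2)q(h)/\gamma^2$. Define $M(h)$ to be $(2n-2)/\gamma$, multiplied by
\[
\begin{array}{ll}
2&\text{if } D\equiv3 \pmod 8,\\
3&\text{if } 3\mid D\text{ and } n\equiv0\pmod 3,\\
5&\text{if } 5\mid D\text{ and } n\equiv0,2\pmod 5.
\end{array}
\]

\begin{theorem}\label{main}
Let $(X,h)$ be a polarized IHS variety of $K3^{[n]}$-type whose transcendental lattice $T$ has rank $r$ and satisfies $\End_{\rm Hdg}(T_\QQ)=\QQ$. If
\[
\min(k,2n-k)<r(r+1)/2,
\]
then $Z_k(X)$ is annihilated by a power of $M(h)$. In particular, the integral Hodge conjecture holds for $k$-cycles on $X$ if $M(h)=1$.
\end{theorem}

A very general polarized variety satisfies the hypothesis with $r=22$.

\begin{corollary}\label{general}
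Let $(X,h)$ be a very general polarized variety of $K3^{[n]}$-type with $n\le252$. Then the Hodge conjecture holds on $X$ in all degrees with coefficients in $\ZZ[\frac1{30(n-1)}]$. It holds with coefficients in $\ZZ$ if $M(h)=1$, which for each $n$ is the case in infinitely many $20$-dimensional families.
\end{corollary}

For fine moduli spaces of sheaves no primes have to be excluded (Theorem \ref{moduli}). In particular:

\begin{corollary}\label{hilb}
If $S$ is a very general polarized K3 surface and $n\le230$, the integral Hodge conjecture holds in all degrees on $S^{[n]}$.
\end{corollary}

For $k=1$ the theorem of \cite{MO} needs none of our hypotheses, and it is an ingredient of our proof. We do not treat varieties of Kummer type, and we do not decide what happens at the primes dividing $M(h)$ or beyond the stated range.

The proof has three steps. First we find a surface which carries the lattice $T$ with multiplicity prime to a given prime $\ell$. This is a deformation argument as in \cite{MO}, with a semiregular complex in place of a rational curve; the use of twisted semiregular objects follows \cite{Ma6,Pe2}. Next we determine the integral Hodge classes in a ring of symmetric functions, to which Markman's formula for the diagonal \cite{Ma1} reduces the problem. This ring is the integral form of the Fock space that describes the homology of the stack of complexes in the work of Joyce and Gross \cite{Gro}, and the question is one of $\delta$-invariant theory in the spirit of \cite{BV}. Finally, Hilbert schemes of points on the surface supply the divided powers needed to make these classes algebraic. Here we use Cartier's method of curves in formal groups, which Borcherds \cite{Bor} applied to integral forms of vertex algebras.

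\section{Preliminaries}

We work over $\CC$ and fix a prime $\ell$. We write $K(Y)=K^0_{\rm top}(Y)\otimes\Zl$, and $s_a=a!\ch_a$ for the power sums of the Chern roots. Chern classes, and powers $L^t$ of line bundles with $t\in\Zl$, are defined by binomial series. For $Y$ smooth and projective, an element of $K(Y)$ is {\em algebraic} if it has the same Chern character as an element of $K_0(Y)\otimes\Zl$. A cohomology class is algebraic if it is a $\Zl$-linear combination of cycle classes. Chern classes of algebraic elements are algebraic.

\subsection{Varieties of K3 type}

Let $\Lambda$ be the Mukai lattice, that is, $K^0_{\rm top}$ of a K3 surface with the pairing $-\chi(x^\vee\otimes y)$. For $U\in K(X)\otimes\Lambda$ and $\lambda\in\Lambda$ put $U_\lambda=(U,\lambda)\in K(X)$. For $u\in K(Y)\otimes\Lambda$, let $u\cdot U\in K(Y\times X)$ be the exterior product contracted by the pairing. The dual $U^\vee$ and the classes $\ch(U)$, $s_a(U)$ are taken in the first factor.

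Let $M$ be a projective fine moduli space of Gieseker stable sheaves of class $v$ on a K3 surface, with $v^2=2n-2>0$. A universal sheaf gives an element $U\in K(M)\otimes\Lambda$ with $s_0(U)=v$. We use the following facts.

\begin{enumerate}
\item[(M1)] The map $\lambda\mapsto c_1(U_\lambda)$ is a Hodge isometry $v^\perp\to H^2(M,\ZZ)$ (Mukai, O'Grady, Yoshioka), and $H^*(M,\ZZ)$ is torsion free \cite{Ma2}.
\item[(M2)] The class of the diagonal of $M$ is $c_{2n}(U^\vee\cdot U)$ \cite{Ma1}.
\item[(M3)] The class $\bar u=\ch(U)\exp(-c_1(U_v)/v^2)$ is invariant under $\mathfrak{so}(v^\perp)$, acting on $\Lambda$ in the natural way and on $H^*(M)$ by Verbitsky's derivations. Integrals of polynomials in the homogeneous components of classes $(\bar u,\lambda_i)$ depend only on the Gram matrix of $v$ and the $\lambda_i$. See \cite{Ma3} and \cite[\S2]{Ob}.
\end{enumerate}

The complexification of $\mathfrak{so}(v^\perp)$ contains the Weil operator of $M$ and of each of its deformations. If $\omega$ is the symplectic form, the contractions with elements of $H^1(T_M)$ are the operators $\bar\omega\wedge\lambda$ with $\lambda\in H^{1,1}(M)$.

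Let $\mathfrak M_v$ be the component of the moduli space of marked IHS manifolds containing $M$. Its period map is a surjective local isomorphism, and it is one-to-one over the periods whose Picard lattice is generated by a positive class \cite[Theorem 2.2]{Ma4}. Any $X$ of $K3^{[n]}$-type has a natural embedding $H^2(X,\ZZ)=v^\perp\subset\Lambda$, unique up to $O(\Lambda)$. For every identification of $\Lambda$ with the Mukai lattice of a K3 surface and every $M$ as above, this marking of $X$ or its negative lies in $\mathfrak M_v$ \cite[Corollary 9.5, Theorem 9.8]{Ma4}.

We extend the Hodge structure of $H^2(X)$ to $\Lambda$ by declaring $v$ to be a Hodge class. Let $N\subset\Lambda$ be the lattice of Hodge classes, so that $T=N^\perp$ when $X$ is projective. A {\em universal class} on $X$ is an element $U\in K(X)\otimes\Lambda$ whose Chern character is Hodge, and which arises from a universal sheaf by twisting with some $L^t$, where $L\in\Pic(M)$ and $t\in\Zl$, followed by parallel transport in $\mathfrak M_v$. It satisfies (M1)--(M3). For (M2), note that the Chern class is a polynomial in $t$ which is constant on the integers.

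\subsection{Tautological integrals}

Let $\Sigma$ be a smooth projective surface. For a topological $K$-class $\alpha$ on $\Sigma$, let $\alpha^{[m]}$ be the tautological class on the Hilbert scheme $\Sigma^{[m]}$.

\begin{lemma}[Ellingsrud--G\"ottsche--Lehn]\label{egl}
Let $\alpha_1,\alpha_2,\dots$ be $K$-classes on $\Sigma$ with coefficients in a $\QQ$-algebra. Then
\[
\log\sum_{m\ge0}z^m\int_{\Sigma^{[m]}}\exp\Big(\sum_{j\ge1}\ch_j(\alpha_j^{[m]})\Big)
\]
is a linear combination of the numbers $c_1(\alpha_i)c_1(\alpha_j)$, $c_1(\alpha_j)K_\Sigma$, $\ch_2(\alpha_j)$, $K_\Sigma^2$ and $c_2(\Sigma)$. The coefficients are power series depending only on the ranks of the $\alpha_j$.
\end{lemma}

\begin{proof}
The induction in \cite[Theorem 4.1]{EGL} applies to topological classes and to disconnected surfaces. It shows that the coefficient of $z^m$ is a universal polynomial in these numbers. Passing to $t$ disjoint copies of $\Sigma$ multiplies both the numbers and the logarithm by $t$. So only the linear part of the polynomial contributes.
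\end{proof}

\subsection{Deforming complexes}

A perfect complex $E$ on $Y$ is {\em semiregular} if the Buchweitz--Flenner map
\[
\Ext^2(E,E)\to\bigoplus_iH^{i+2}(Y,\Omega^i_Y)
\]
is injective. The image of this map contains $H^2(\O_Y)\cup\ch(E)$, and it contains the contractions of $\ch(E)$ with $H^1(T_Y)$ \cite[\S4]{BF}. If $E$ has rank $\rho\ne0$, put $\kappa(E)=\ch(E)\exp(-c_1(E)/\rho)$. We need the following case of Perry's theorem, which rests on work of Pridham.

\begin{theorem}[{\cite[Theorem 1.1]{Pe2}}]\label{perry}
Let $f:\mathcal Y\to W$ be a smooth proper family of varieties, and let $E$ be a semiregular perfect complex of non-zero rank on $\mathcal Y_0$ with $\Ext^{<0}(E,E)=0$. If $\kappa(E)$ extends to a section of $\bigoplus R^{2i}f_*\QQ$, then $E$ deforms as a twisted perfect complex over an \'etale neighbourhood of $0$.
\end{theorem}

\section{Special surfaces}

From now on $X$ is projective of $K3^{[n]}$-type and $\End_{\rm Hdg}(T_\QQ)=\QQ$. A Hodge class $\beta\in\Lambda\otimes\Lambda\otimes\Zl$, viewed as an endomorphism of $\Lambda\otimes\Zl$, acts on $T$ by a scalar in $\Zl$. We call this scalar the {\em multiplicity} of $\beta$. It vanishes exactly when $\beta\in N\otimes N\otimes\Zl$.

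If $X=S^{[n]}$, the surface $S$ carries $T$ with multiplicity one. A general $X$ has no associated K3 surface. We will find a substitute inside a second IHS variety, attached to another vector $w\in N$.

\subsection{A second symplectic variety}

\begin{proposition}\label{pair}
Let $w\in N$ be primitive, with $\ell\nmid(v,w)$, and suppose that $v$ and $w$ span a positive definite plane. Then there is a projective IHS variety $X'$ of K3 type with $H^2(X',\ZZ)=w^\perp$ as Hodge structures, and there are universal classes $U$ on $X$ and $U'$ on $X'$, such that $U'^\vee\cdot U$ is algebraic.
\end{proposition}

Let $N_0$ be the saturation of $\ZZ v+\ZZ w$. Let $\Omega$ be the component of the period domain of $N_0^\perp$ which contains the period of $X$. We first choose a convenient point of $\Omega$.

\begin{lemma}\label{point}
There is a projective K3 surface $S$, with Mukai lattice $\Lambda$ and period in $\Omega$, such that $v$ is the Mukai vector of $S^{[n]}$ and $w$ is that of a projective fine moduli space $M$. Moreover, $N_0\cap v^\perp$ and $N_0\cap w^\perp$ contain ample classes of $S^{[n]}$ and $M$ respectively.
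\end{lemma}

\begin{proof}
Choose a basis $v,e_1$ of $N_0$ such that $w=a_1v+be_1$ with $b<0$. For $j\gg0$ put $e=e_1+jv$ and $g=(v,e)$. Then $w=av+be$ with $a=a_1-bj>0$, and $(2n-2)e^2=\Delta+g^2$, where $\Delta>0$ is the discriminant of $N_0$. As $\gcd(a_1,b)=1$, there are infinitely many $j$ for which $a$ is prime to $w^2$. We only consider these.

Take $S$ with $\Pic(S)=\ZZ H$ and $H^2=e^2$. The vectors $(1,0,1-n)$ and $(0,H,-g)$ span a primitive copy of $N_0$. Primitive embeddings of $N_0$ in $\Lambda$ are unique up to isometry, so we may identify these vectors with $v$ and $e$. Changing the identification by $-1$ on a hyperbolic plane in $N_0^\perp$ if necessary, we put the period of $S$ in $\Omega$. The vector $w$ has rank $a$ and first Chern class $bH$. The space $M=M_H(w)$ is projective because $\gcd(a,b)=1$, and it is fine because $\gcd(a,w^2)=1$.

For ampleness we use the description of the Mori cone in \cite[Theorem 12.2]{BM}. On a moduli space of dimension $2d$, a class in the positive cone which is not ample has non-positive degree on some integral class $C$ in the Mori cone with $-(d+3)/2\le q(C)<0$.

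On $S^{[n]}$, the line $(N_0\cap v^\perp)_\QQ$ is spanned by $h_0=(2n-2)H-gB$, where $2B$ is the exceptional divisor. Write $C=xH-y\tau$, where $\tau$ is the exceptional curve class, so that $B\cdot\tau=-1$ and $q(\tau)=-1/(2n-2)$. Suppose $h_0\cdot C\le0$. Then $x>0$, since $H$ is nef and $h_0\cdot\tau>0$. The inequality reads $x(\Delta+g^2)\le gy$. Hence $y>xg$ and
\[
(2n-2)q(C)=x^2(\Delta+g^2)-y^2\le y(xg-y)\le-y<-g .
\]
This is impossible for large $j$.

On $M$, let $h'=\pm(w^2v-(v,w)w)$, with the sign that puts it in the positive cone. Its square is independent of $j$. The Donaldson class $L=\pm(0,H,bH^2/a)$ is nef \cite[\S8.2]{HL}, and
\[
(h',L)^2/q(L)=(w^2)^2b^2H^2/a^2
\]
is bounded as $j\to\infty$. So $h'$ and $L$ are at bounded hyperbolic distance. If $h'$ is not ample, some $C$ as above is orthogonal to a class between $h'$ and $L$, and then $h'\cdot C$ is bounded. Thus $h'$ and $w^2C$ span a rank two sublattice of $\Pic(M)$ of bounded discriminant. This is impossible for large $j$, since $\Pic(M)$ has rank two and discriminant $-w^2H^2$.
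\end{proof}

Let $\F$ and $\I$ be universal sheaves for $M$ and $S^{[n]}$, and let
\[
E=R\pi_*(\F^\vee\otimes\I),\qquad \pi:M\times S\times S^{[n]}\to M\times S^{[n]},
\]
all operations being derived. The rank of $E$ is $-(v,w)\ne0$.

\begin{lemma}\label{semireg}
The complex $E$ is semiregular, and $\Ext^{<0}(E,E)=0$.
\end{lemma}

\begin{proof}
The functor $D^b(S)\to D^b(S^{[n]})$ with kernel $\I$, followed by its right adjoint, has kernel $\bigoplus_{j=0}^{n-1}\O_\Delta[-2j]$; see \cite{Add} and \cite[Theorem 1.1(1)]{MM}. Therefore
\[
\Ext^i(E,E)=\bigoplus_{j=0}^{n-1}\Ext^{i-2j}(\F,\F).
\]
This vanishes for $i<0$. The relative Ext sheaves of $\F$ over $M$ are $\O_M$, $T_M$ and $\O_M$. Hence $\dim\Ext^2(\F,\F)\le1+21+1$ and $\dim\Ext^2(E,E)\le24$. It remains to show that the semiregularity map has rank at least $24$.

Let $U',U$ be the classes of $\F,\I$, so that $[E]=-U'^\vee\cdot U$. By (M3), contracting $\ch(U)$ with an element of $H^1(T_{S^{[n]}})$ amounts to applying an operator $\bar\omega\wedge\lambda$ to the factor $\Lambda$, up to a multiple of $\bar\omega\cup\ch(U)$. Here $\lambda$ runs through $\Lambda^{1,1}\cap v^\perp$. The same holds on $M$ with $\Lambda^{1,1}\cap w^\perp$, and these two subspaces span $\Lambda^{1,1}$. So the image of the semiregularity map contains
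\[
\big(\ch U'^\vee,(\bar\omega\wedge\lambda)\ch U\big)+(x\,\bar\omega_{S^{[n]}}+y\,\bar\omega_M)\cup\big(\ch U'^\vee,\ch U\big)
\]
for all $(\lambda,x,y)$ in the $24$-dimensional space $\Lambda^{1,1}\oplus\CC^2$.

Suppose that this class vanishes. By (M1), every $\mu\in\bar\omega^\perp\subset\Lambda_\CC$ is the value of $\ch U'^\vee$ on a class in $H_0(M,\CC)\oplus H_2(M,\CC)$ whose cap product with $\bar\omega_M$ is zero. Evaluating on this class gives
\[
(\lambda,\mu)\ch(U_{\bar\omega})=x\,\bar\omega\cup\ch(U_\mu).
\]
Take $\mu\ne0$ orthogonal also to $\lambda$ and $v$. Then $x\,\bar\omega\cup\mu=0$ in $H^4(S^{[n]})$, so $x=0$. Now $(\lambda,\mu)=0$ for all $\mu\in\bar\omega^\perp$, so $\lambda=0$. Finally $y=0$, because $E$ has non-zero rank.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pair}]
Since $\ell\nmid(v,w)$, we can twist the classes of $\I$ and $\F$ by $\Zl$-powers of line bundles so that $c_1(U_w)=0$ and $c_1(U'_v)=0$. Then $\ch(U'^\vee\cdot U)=-\kappa(E)$. By (M3), both $\ch(U)$ and $\ch(U')$ remain Hodge as long as the period stays in $\Omega$.

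Let $\mathfrak P\subset\mathfrak M_w\times\mathfrak M_v$ be the set of pairs with the same period in $\Omega$. The map $\mathfrak P\to\Omega$ is a surjective local isomorphism, and it is one-to-one outside a countable union of hypersurfaces. So $\mathfrak P$ is connected. It contains $(M,S^{[n]})$ and a pair $(X',X)$. All the manifolds involved are projective, since $N_0$ provides a $(1,1)$-class of positive square.

By Lemma \ref{point}, a neighbourhood of $(M,S^{[n]})$ in $\mathfrak P$ is an open subset of the base $W$ of an algebraic family of polarized pairs. Indeed, add level structures to the two polarized moduli spaces and take their fibre product over an arithmetic quotient of $\Omega$; the period maps are algebraic by Borel's theorem. The class $\kappa(E)$ remains Hodge over $W$, so it is monodromy invariant after a finite \'etale base change. Shift $E$ so that its rank $\rho$ is positive. By Theorem \ref{perry} and Lemma \ref{semireg}, it deforms to twisted complexes $E_t$ on the nearby fibres. The complex $E_t^{\otimes\rho}\otimes\det(E_t)^{-1}$ is untwisted and has Chern character $\kappa(E)^\rho$.

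Over a small polydisc in $\mathfrak P$ the family of products is Moishezon, since $N_0$ provides a relatively big line bundle. The relative Douady space of subvarieties then has countably many components, each proper over the base \cite{Fuj}. Structure sheaves of subvarieties generate $K_0$. So the locus where a given flat class lies in $\ch(K_0)$ is a countable union of closed analytic subsets, and it is the whole polydisc if it has an interior point. Moving along a path from $(M,S^{[n]})$ to $(X',X)$, we obtain $\xi\in K_0(X'\times X)$ with $\ch(\xi)=\kappa(E)^\rho$. As $\ell\nmid\rho$, the binomial series $\rho\,(\xi/\rho^\rho)^{1/\rho}$ defines an element of $K_0\otimes\Zl$ with Chern character $\kappa(E)$.
\end{proof}

\subsection{Multiplicities}

Let $C_i=\frac1{i+1}\binom{2i}i$ be the Catalan numbers, and put
\[
F(m,\varepsilon)=(m+1)\sum_{i\ge0}C_i\;m(m-1)\cdots(m-i+1)\;\varepsilon^i .
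\]
The sum is finite if $m$ is a non-negative integer or an element of $\FF_\ell$.

\begin{lemma}\label{mult}
Let $\dim X'=2d$, let $e\in N\otimes\Zl$ satisfy $(w,e)=1$, and put $U''=U'\otimes\det(U'_e)^{-1}$. Then for all $t\in T$,
\[
\int_{X'}c_{2d-2}(U''_w)\,t^2=F(w^2/2,\,e^2/2)\,q(t).
\]
\end{lemma}

\begin{proof}
By (M3) we may compute on a Hilbert scheme $S^{[d]}$, with $w=(1,0,1-d)$ and $e=(0,\lambda,-1)$, where $\lambda$ and $t$ are orthogonal classes in $H^2(S,\QQ)$. We regard $H^2(S)$ as a subspace of each $H^2(S^{[m]})$. For $\alpha=[\O_S]-c\,[\O_{\rm pt}]$ we claim that
\begin{equation}\label{series}
\sum_mz^m\int_{S^{[m]}}c(\alpha^{[m]})\exp(L)=(1+z)^c\exp(zL^2/2),\qquad L\in H^2(S,\QQ).
\end{equation}
(See \cite{GK} for more general formulas.) By Lemma \ref{egl}, the left side is $\exp(cA_1+L^2A_2+A_3)$ for universal series $A_i(z)$. The bundle $\O^{[m]}$ has rank $m$ and a trivial summand. So $c_{2m}(\O^{[m]})=0$ for $m\ge1$, and $c_{2m-2}(\O^{[m]})=0$ for $m\ge2$. This gives $A_3=0$ and $A_2=z/2$. For $c=d$, the class $\I_w$ on $S^{[d]}$ differs from $\alpha^{[d]}$ by a trivial bundle. By (M2), the coefficient of $z^d$ in $\exp(dA_1)$ is therefore $1$ for all $d\ge2$, and this is clear for $d=1$. These conditions determine $A_1=\log(1+z)$, which proves \eqref{series}.

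Now $\I_w$ has rank $2d-2$, and $U''_w$ is its twist by a class with $c_1=\pm\lambda$. Hence
\[
c_{2d-2}(U''_w)=\sum_jc_{2d-2-j}(\I_w)(\pm\lambda)^j .
\]
Put $\varepsilon=\lambda^2/2=e^2/2$. By \eqref{series}, the terms with $j$ odd contribute nothing to the integral, and the term $j=2i$ contributes $\binom d{i+1}\frac{(2i)!}{i!}\varepsilon^iq(t)$. The sum is $F(d-1,\varepsilon)q(t)$.
\end{proof}

We say that $\ell$ is {\em good} for $X$ if there are $w,e\in N/\ell N$ with
\[
(v,w)\ne0,\qquad (w,e)=1,\qquad F(w^2/2,\,e^2/2)\ne0\quad\text{in }\FF_\ell .
\]

\begin{proposition}\label{surface}
If $\ell$ is good, there is a universal class $U$ on $X$ with the following properties.
\begin{enumerate}
\item[(i)] $U_\lambda$ is algebraic for all $\lambda\in N$.
\item[(ii)] There are a smooth projective surface $\Sigma$ and a class $u\in K(\Sigma)\otimes\Lambda$ of rank zero, with $\ch(u)$ Hodge, such that $u\cdot U$ is algebraic and the multiplicity of $\int_\Sigma s_1(u)\otimes s_1(u)$ is a unit in $\Zl$.
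\end{enumerate}
\end{proposition}

\begin{proof}
The vectors of $N\otimes\mathbb R$ which span a positive definite plane with $v$ form a non-empty open cone. Lift $w$ to a primitive vector of $N$ in this cone, and lift $e$ to $N\otimes\Zl$ so that $(w,e)=1$. Apply Proposition \ref{pair}. Restricting $U'^\vee\cdot U$ to fibres shows that $U_w$ and $U'_v$ are algebraic.

Let $C\to X'$ be a smooth projective curve. Restrict $U'^\vee\cdot U$ to $C\times X$ and push forward to $X$. The result is $U_\lambda$ with $\lambda=\chi(\O_C)w-\int_Cs_1(U')$. The image of $\lambda$ in $(\Lambda/\ZZ w)\otimes\Zl=H_2(X',\Zl)$ is $-[C]$. By the theorem of Mongardi and Ottem \cite[Theorem 0.1]{MO}, the classes $[C]$ generate $N/\ZZ w$. This proves (i). By symmetry, $U'_\lambda$ is also algebraic for $\lambda\in N$.

It follows that $c_{2d-2}(U''_w)$ is a $\Zl$-linear combination of classes of smooth projective surfaces $\Sigma_i\to X'$. Put $u_i=U'^\vee|_{\Sigma_i}-w$, so that $u_i\cdot U$ is algebraic. By Lemma \ref{mult}, the same linear combination of the multiplicities of the $u_i$ is a unit. So one of these multiplicities is a unit.
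\end{proof}

We finish the section with the lattice computation that explains $M(h)$.

\begin{lemma}\label{good}
Every prime $\ell\nmid M(h)$ is good.
\end{lemma}

\begin{proof}
The saturation $N_h$ of $\ZZ v+\ZZ h$ has a basis $v$, $(h+bv)/\gamma$ with $b$ prime to $\gamma$. So its discriminant is $D$, and $(v,N_h)=\frac{2n-2}\gamma\ZZ$. Thus $v$ is not in the radical of the plane $P=N_h/\ell N_h$. We look for $w$ and $e$ in $P$.

If $P$ is hyperbolic, choose an isotropic $w$ with $(v,w)\ne0$ and note that $F(0,\varepsilon)=1$. This covers $\ell=2$. Indeed, the bilinear form on $P$ is then alternating and non-zero, so $D\equiv3\pmod4$, and the hypothesis gives $D\equiv7\pmod8$. From now on $\ell$ is odd.

If $P$ is anisotropic, the $\ell+1$ vectors with $w^2=2$ span $P$, and we choose one with $(v,w)\ne0$. We have $F(1,\varepsilon)=2(1+\varepsilon)$. As $e$ runs through $w/2+w^\perp$, the number $e^2/2$ takes at least two values, so some $e$ works.

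It remains to treat $\ell\mid D$. Then $v^2\ne0$ in $\FF_\ell$. Take $w\in\FF_\ell^*v$ and $e=w/w^2$. The number $m=w^2/2$ runs through the square class of $n-1$, and $e^2/2=1/(4m)$. Put $s=(\ell-1)/2$ and
\[
g(x)=\sum_{i=0}^{s}C_i4^{-i}\prod_{j=0}^{i-1}(1-jx)\in\FF_\ell[x].
\]
Since $\ell\mid C_i$ for $s<i\le\ell-2$, we have $F(m,1/(4m))=(m+1)g(1/m)$. Moreover
\[
\deg g\le s-1,\qquad g(1)=5/4,\qquad g(0)=2-2^{-\ell}\binom{\ell+1}{s+1}=2 .
\]
Let $\eta=\pm1$ be the Legendre symbol of $n-1$. If no $w$ works, then $(1+x)g(x)$ vanishes at the $s$ roots of $x^s=\eta$. Hence $(1+x)g(x)=2(1-\eta x^s)$, and setting $x=1$ gives $5/2=2(1-\eta)$. So either $\eta=1$ and $\ell=5$, or $\eta=-1$ and $\ell=3$. In both cases $\ell\mid M(h)$.
\end{proof}

\begin{example}
For the variety of lines on a very general cubic fourfold we have $N=A_2$, $D=3$ and $M(h)=2$. Here $w^2/2$ is odd for every primitive $w$, so $2$ is not good. The existence of surfaces with odd multiplicity is the kind of condition that governs the decomposition of the diagonal of the cubic in \cite{Voi,Shen}.
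\end{example}

\section{Hodge classes among symmetric functions}

Let $V_\QQ$ be the polynomial algebra on symbols $p_a(\lambda)$, for $a\ge1$, linear in $\lambda\in\Lambda_\QQ$. We give $p_a(\lambda)$ {\em weight} $a$ and {\em degree} $1$. Let $V$ be the $\Zl$-subalgebra generated by the elements $h_a(\lambda)$ defined by
\[
\sum_ah_a(\lambda)z^a=\exp\Big(\sum_ap_a(\lambda)z^a/a\Big),\qquad\lambda\in\Lambda .
\]
A basis $e_1,\dots,e_{24}$ of $\Lambda$ identifies $V$ with a tensor product of $24$ rings of symmetric functions \cite[Chapter I]{Mac}. So $V$ is a polynomial ring on the $h_a(e_i)$. It is also a $\lambda$-ring, with $\psi^mp_a(\lambda)=p_{am}(\lambda)$. Thus for $\zeta\in V$ the series
\[
\sigma_z(\zeta)=\exp\Big(\sum_m\psi^m(\zeta)z^m/m\Big)
\]
has coefficients in $V$.

The part $V_k$ of weight $k$ inherits a Hodge structure from $\Lambda$. We call an element of $V$ Hodge if each of its weight components is. Let $V_N$ be the subalgebra generated by the $h_a(\lambda)$ with $\lambda\in N$. It is saturated in $V$, since $N$ is primitive. We view $p_a$ as an element of $V\otimes\Lambda$. If $\lambda_i$ runs through a basis of $N$, the elements
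\begin{equation}\label{basic}
(p_a,p_b)\quad(a<b),\qquad \tfrac12(p_a,p_a),\qquad p_a(\lambda_i)
\end{equation}
are Hodge. They lie in $V$ because $\Lambda$ is even and unimodular.

\begin{theorem}\label{invariants}
If $k<r(r+1)/2$, every Hodge class in $V_k$ is a polynomial over $\Zl$ in the coefficients of the series $\sigma_z(\zeta)$, with $\zeta$ as in \eqref{basic}.
\end{theorem}

Over $\QQ$ this is classical. The integral statement depends on the following lemma.

\begin{lemma}\label{syzygy}
Let $y_{a,i}$, for $\ell\nmid a$ and $1\le i\le r$, be variables of weight $a$. For $b=a\ell^j$ put $P_b=(y_{a,1}^{\ell^j},\dots,y_{a,r}^{\ell^j})$. Then the vectors $P_b$, $b\ge1$, satisfy no non-trivial linear relation over $\FF_\ell[y]$ of weight less than $r(r+1)/2$.
\end{lemma}

\begin{proof}
Let $\sum c_bP_b=0$ be such a relation; its weight is that of the terms $c_bP_b$. We may assume that for each $a$ it is homogeneous of some degree $m_a$ in $y_{a,1},\dots,y_{a,r}$. It then involves only indices in $J=\{a\ell^j:\ell^j\le m_a\}$. The elements of $J'=\{b:\ell b\in J\}$ have sum less than $\sum am_a<r(r+1)/2$, so $|J'|<r$. Add new integers prime to $\ell$ to $J$, if necessary, so that $|J|>r$. This does not change $J'$. Now $J$ is a union of $|J|-|J'|$ chains $\{a,a\ell,\dots,a\ell^{l_a-1}\}$, of lengths $l_a\le r$.

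We bound the locus where the $r\times|J|$ matrix $(P_b)_{b\in J}$ has rank less than $r$. Let $\varphi\in\PP^{r-1}(\overline\FF_\ell)$ have coordinates spanning an $\FF_\ell$-space of dimension $t$. Such $\varphi$ depend on $t-1$ parameters. The equation $\varphi(P_{a\ell^j})=0$ is equivalent to $\sum_i\varphi_i^{\ell^{-j}}y_{a,i}=0$. By Moore's determinant, these equations have rank $\sum_a\min(l_a,t)$. So the locus has codimension at least
\[
\min_{1\le t\le r}\Big(\sum_a\min(l_a,t)-t+1\Big).
\]
The expression in brackets is concave in $t$. Its values at $t=1$ and $t=r$ are $|J|-|J'|$ and $|J|-r+1$. Hence the locus has the expected codimension $|J|-r+1$, and the Buchsbaum--Rim complex of the matrix is exact \cite[Theorem A2.10]{Eis}. All relations are therefore generated by those given by Cramer's rule for $r+1$ columns. These have weight at least $1+2+\dots+(r+1)$, a contradiction.
\end{proof}

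\begin{proof}[Proof of Theorem \ref{invariants}]
By Zarhin \cite{Zar}, the Hodge group of $\Lambda$ is $SO(T_\QQ)$. By Weyl's theorem, its invariants in $V_\QQ$ are generated by the elements \eqref{basic} and by the determinants of the $T$-components of $r$ distinct vectors $p_a$. Such a determinant has weight at least $r(r+1)/2$, so it does not occur in our range.

Put $\psi=\psi^\ell$ and $\delta(f)=(\psi f-f^\ell)/\ell$. Each $\delta^j(\zeta)$ is an integral polynomial in the coefficients of $\sigma_z(\zeta)$. For every $\zeta$ in \eqref{basic} whose indices $a,b$ (or $a$) are not all divisible by $\ell$, introduce variables $\delta^jZ_\zeta$, $j\ge0$, of the same weight as $\delta^j\zeta$. Let $A$ be the polynomial ring over $\Zl$ in these variables. It has a Frobenius lift $\psi$, given by $\psi(\delta^jZ_\zeta)=(\delta^jZ_\zeta)^\ell+\ell\,\delta^{j+1}Z_\zeta$. The map
\[
\phi:A\to V,\qquad\delta^jZ_\zeta\mapsto\delta^j\zeta
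\]
commutes with $\psi$, and the elements $\phi(\psi^jZ_\zeta)$ run once through the whole list \eqref{basic}. So $\phi(A_k)$ has finite index in the module of Hodge classes of $V_k$. To prove equality it suffices to show that $A_k/\ell\to V_k/\ell$ is injective for $k<r(r+1)/2$.

We use differentials. Since $\psi$ maps $\Omega^1_A$ into $\ell\,\Omega^1_A$, the forms $\ell^{-j}d(\psi^jZ_\zeta)$ are integral. They are a basis of $\Omega^1_A$, being unitriangular in the $d(\delta^jZ_\zeta)$. We label them $\theta_{ab}$ and $\theta'_{ai}$ according to \eqref{basic}. Likewise the coordinates of the vectors $\eta_a=dp_a/a$ are a basis of $\Omega^1_V$. Let $g_{ab}$ be the largest power of $\ell$ dividing both $a$ and $b$. Then
\[
\phi(\theta_{ab})=\frac a{g_{ab}}(\eta_a,p_b)+\frac b{g_{ab}}(\eta_b,p_a)\quad(a<b),
\]
\[
\phi(\theta_{aa})=\frac a{g_{aa}}(\eta_a,p_a),\qquad
\phi(\theta'_{ai})=\frac a{g_{aa}}(\eta_a,\lambda_i).
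\]

Suppose that $Q\ne0$ in $A/\ell$ is a homogeneous element of the kernel, of minimal weight $k<r(r+1)/2$. It is not an $\ell$-th power, because $V/\ell$ is reduced. So $dQ\ne0$. Expand $dQ$ in the basis above, and let $c_{ab}=c_{ba}$ and $c'_{ai}$ be the images of its coefficients in $V/\ell$. By minimality they are not all zero. The coefficient of $\eta_a$ in $\phi(dQ)=0$ gives
\begin{equation}\label{row}
\sum_b\frac a{g_{ab}}c_{ab}\,p_b+\frac a{g_{aa}}\sum_ic'_{ai}\lambda_i=0\qquad\text{in }(V/\ell)\otimes\Lambda .
\end{equation}

Pair this with a basis $t_1,\dots,t_r$ of $T$, which kills the second sum. The elements $y_{b,i}=p_b(t_i)$ with $\ell\nmid b$ are part of a system of homogeneous polynomial generators of $V/\ell$, and $p_{\ell b}(t_i)=p_b(t_i)^\ell$ in $V/\ell$. Expanding in the remaining generators, we get relations as in Lemma \ref{syzygy}, of weight at most $k-a$. Hence $(a/g_{ab})c_{ab}=0$ for all $a,b$. One of $a/g_{ab}$ and $b/g_{ab}$ is prime to $\ell$, so all $c_{ab}$ vanish. Then \eqref{row} shows that all $c'_{ai}$ vanish, a contradiction.
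\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\ell$ be good, and take $U$, $\Sigma$ and $u$ as in Proposition \ref{surface}. Let $\bar V$ be the quotient of $V$ by the elements of weight greater than $2n$. There is a ring homomorphism
\[
U^*:\bar V\to H^*(X,\Zl),\qquad p_a\mapsto s_a(U).
\]
Let $\A\subset\bar V$ be the preimage of the algebraic classes. It is a graded subring, and it contains the image of $V_N$ by Proposition \ref{surface}(i). We set $p_0=v$.

It is convenient to extend scalars to a discrete valuation ring $R$ which is faithfully flat over $\Zl$ and has infinite residue field, for example $\ZZ[x]_{(\ell)}$. We have $\A_R\cap\bar V=\A$. Call a series $G\in1+z\bar V_R[[z]]$ {\em Gaussian} if the coefficients of $\log G$ are Hodge and of degree at most $2$. The series $\sigma_z(\zeta)$ of Theorem \ref{invariants} are Gaussian.

\begin{proposition}\label{gauss}
The coefficients of every Gaussian series lie in $\A_R$.
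\end{proposition}

\begin{proof}
Let $\mathcal G$ be the group of Gaussian series with coefficients in $\A_R$. It is stable under the substitutions $z\mapsto cz^m$ for $c\in R$. So the coefficients of $z$ in its elements form an $R$-module $\mathcal T$. We claim that $\mathcal T$ contains every Hodge element $\zeta\in\bar V_R$ of degree at most $2$.

The claim implies the proposition. If $G=1+\zeta z^m+\cdots$ is Gaussian, then $\zeta$ is such an element. So we can divide $G$ by a member of $\mathcal G$ to remove the term $\zeta z^m$. Continuing in this way expresses $G$ as a $z$-adically convergent product of members of $\mathcal G$.

To prove the claim, let $\zeta_{ab}$, for $a+b\le2n$, be the matrix of second derivatives $\partial^2\zeta/\partial p_a(e_i)\partial p_b(e_j)$. Its entries lie in $R$. Indeed, $h_a=p_a/a$ modulo terms of higher degree, so the entries are the Hall scalar products of $\zeta$ with $h_a(e_i)h_b(e_j)$. Thus $\zeta_{ab}$ is a Hodge element of $\Lambda\otimes\Lambda\otimes R$, and it has a multiplicity $c_{ab}(\zeta)=c_{ba}(\zeta)\in R$.

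If all $c_{ab}(\zeta)$ vanish, then $\zeta$ is an $R$-linear combination of elements $\zeta'\in V_N$ of degree at most $2$. Since $\sigma_z(\zeta')\in\mathcal G$, we get $\zeta\in\mathcal T$. It therefore suffices to realize every symmetric array $(c_{ab})$ by an element of $\mathcal T$.

For $f\in1+yR[y]$, denote also by $f$ the corresponding multiplicative characteristic class. Let $\mathbf U$ be the tautological $\Lambda$-valued class of rank $v$ on the classifying space $BU^{24}$. Its power sums $s_a(\mathbf U)=p_a$ identify the $\Zl$-cohomology of this space with $V$. Put
\[
G_f=\sum_{m\ge0}z^m\int_{\Sigma^{[m]}}f(u^{[m]}\cdot\mathbf U)\ \in\ 1+z\bar V_R[[z]].
\]
The class $u^{[m]}\cdot U$ on $\Sigma^{[m]}\times X$ is the transform of $u\cdot U$ by the universal subscheme, so it is algebraic. Hence the coefficients of $G_f$ lie in $\A_R$.

Write $\log f=\sum f_ay^a$. As $u$ has rank zero,
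\[
f(u^{[m]}\cdot\mathbf U)=\exp\Big(\sum_{j\ge1}\big(\ch_j(u^{[m]}),q_j\big)\Big),\qquad
q_j=\sum_{a\ge j}\frac{a!}{(a-j)!}f_a\,p_{a-j}.
\]
The $q_j$ have degree at most $1$, and $\ch(u)$ is Hodge. So Lemma \ref{egl}, applied to $\alpha_j=(u,q_j)$, shows that $G_f$ is Gaussian. Thus $G_f\in\mathcal G$. Its coefficient of $z$ is
\[
\zeta_f=\int_\Sigma\Big(\tfrac12\big(s_1(u),q_1\big)^2+\big(\ch_2(u),q_2\big)\Big).
\]
If $f'/f=\sum\varphi_by^b$, then $q_1=\sum\varphi_bp_b$. Therefore $c_{ab}(\zeta_f)=c\,\varphi_a\varphi_b$, where $c$ is the unit from Proposition \ref{surface}(ii).

For $f=1+sy$ we obtain the vector $\varphi(s)=((-1)^bs^{b+1})_{1\le b\le2n}$. For $f=(1+sy)(1+ty)$ we obtain $\varphi(s)+\varphi(t)$. The vectors $\varphi(s)$, $s\in R$, span $R^{2n}$ by Vandermonde's determinant, since the residue field is infinite. So the tensor squares of the vectors $\varphi(s)$ and $\varphi(s)+\varphi(t)$ span all symmetric matrices. This proves the claim.
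\end{proof}

\begin{theorem}\label{local}
If $\ell$ is good and $\min(k,2n-k)<r(r+1)/2$, then $Z_k(X)\otimes\Zl=0$.
\end{theorem}

\begin{proof}
Define a ring homomorphism $\Psi:V_\QQ\to\bar V_\QQ$ by
\[
\Psi(p_a)=-\sum_{b\ge0}\binom{-a}bp_b .
\]
It maps $V$ into $\bar V$. Indeed, if $p_b(\lambda)=\sum_jy_j^b$ for $b\ge1$, then $\Psi$ sends $\sum h_a(\lambda)z^a$ to
\[
(1-z)^{(v,\lambda)}\prod_j\frac{1-z(1+y_j)^{-1}}{1-z}.
\]
It also preserves Hodge elements and does not increase the degree. So $\Psi(\sigma_z(\zeta))$ is Gaussian for every $\zeta$ in \eqref{basic}.

The splitting principle and the identity $1+y-x=(1+y)(1-x(1+y)^{-1})$ give, on $X\times X$,
\begin{equation}\label{chern}
c(U^\vee\cdot U)={\rm pr}_2^*c(U_v)\,\exp\Big(\sum_{a\ge1}\frac1a\big({\rm pr}_1^*s_a(U),\,{\rm pr}_2^*U^*\Psi(p_a)\big)\Big).
\end{equation}
Let $\Gamma\in H_{2k}(X,\ZZ)$ be a Hodge class, and put
\[
U_*\Gamma=\int_\Gamma\exp\Big(\sum_{a\ge1}\frac1a\big(s_a(U),p_a\big)\Big).
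\]
By Cauchy's identity \cite[I.4]{Mac}, this element lies in $V_k$. It is Hodge because $\ch(U)$ is. Write $c(U_v)=U^*\mathbf c$ with $\mathbf c$ in the image of $V_N$. By (M2) and \eqref{chern}, the Poincar\'e dual of $\Gamma$ is $U^*\xi$, where $\xi$ is the component of weight $2n-k$ of $\mathbf c\,\Psi(U_*\Gamma)$. This holds with $\Zl$-coefficients, since $H^*(X,\ZZ)$ is torsion free. We must show that $\xi\in\A$.

If $k<r(r+1)/2$, apply Theorem \ref{invariants} to $U_*\Gamma$. It shows that $\Psi(U_*\Gamma)$ is a polynomial in coefficients of Gaussian series. If $2n-k<r(r+1)/2$, apply the theorem to the Hodge class $\xi$, which is then itself such a polynomial. In both cases $\xi\in\A$ by Proposition \ref{gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $Z_k(X)$ is finitely generated. By Lemma \ref{good} and Theorem \ref{local}, its localization at every prime $\ell\nmid M(h)$ vanishes.
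\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
We have $r(r+1)/2=253$ and $\min(k,2n-k)\le n$, and every prime factor of $M(h)$ divides $30(n-1)$. For the last assertion, take the very general deformation of $(S^{[n]},(2n-2)H-B)$, where $H$ is primitive and $H^2=60j$ with $j\ge1$. Here $\gamma=2n-2$ and $D=120(n-1)j-1$, so $M(h)=1$.
\end{proof}

\section{Application to moduli spaces of sheaves}

\begin{theorem}\label{moduli}
Let $S$ be a projective K3 surface whose transcendental lattice $T$ has rank $r$ and satisfies $\End_{\rm Hdg}(T_\QQ)=\QQ$. Let $X$ be a projective moduli space of stable sheaves on $S$, of dimension $2n\ge4$, whose Mukai vector $v$ pairs to $1$ with some algebraic class. Then the integral Hodge conjecture holds for $k$-cycles on $X$ whenever $\min(k,2n-k)<r(r+1)/2$.
\end{theorem}

\begin{proof}
The lattice $N=\ZZ\oplus\Pic(S)\oplus\ZZ$ is generated by the isotropic vectors $(0,0,1)$ and $(1,L,L^2/2)$. Each of them pairs to $1$ with some $e\in N$. Given $\ell$, one of them, say $w$, satisfies $\ell\nmid(v,w)$. Since $F(0,\varepsilon)=1$, every prime is good, and Theorem \ref{local} applies.
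\end{proof}

For a very general polarized K3 surface we have $r=21$ and $r(r+1)/2=231$. This gives Corollary \ref{hilb}.

\begin{remark}
The bound in Theorem \ref{invariants} is sharp even over $\QQ$. In weight $r(r+1)/2$, the determinant of the $T$-components of $p_1,\dots,p_r$ is a Hodge class which changes sign under reflections of $T$. All the cycles constructed in the proof of Proposition \ref{gauss} come from $O(T)$-invariant elements of $V$. Determinant classes would therefore need a different source of cycles.
\end{remark}

\end{document}
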